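\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\mom}{\mathbf m}
\DeclareMathOperator{\Sto}{Sto}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PB}{PB}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\trdeg}{trdeg}

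\begin{document}

\title{First integrals of local wild mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Local wild mapping class groups act on wild character varieties by braiding Stokes data. We determine the first integrals of this action, and the closures of its very general orbits, for every complex reductive group and every untwisted irregular type. The answer is read off from the fission of the structure group. In type $A$, a node of the fission tree with two children freezes its Stokes data, while at a node with three or more children only the eigenvalues of two partial monodromies are conserved.

At nodes of the second kind, and at their analogues in all types, we prove more: the action has no differential invariants besides those of the Poisson bracket and its Casimir functions. This extends, for generic parameters, the theorem of Cantat and Loray on Painlev\'e VI to all ranks and pole orders. In genus at least two we also determine the first integrals of the global wild mapping class group.
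\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{General aim}

Wild mapping class groups act on wild character varieties, and these actions are the nonlinear monodromy of the isomonodromy equations of connections with irregular singularities. Dou\c{c}ot, Rembado and Tamiozzo~\cite{DRT} computed the local pieces of these groups, with the stated purpose of studying the actions afterwards. This article answers the first question that one asks about the actions: what do they conserve, and how large are their orbits?

We recall the background in \S\ref{sec:background}, state the results in \S\ref{sec:results}, and illustrate them in \S\ref{sec:example}.

\subsection{Dynamics on tame and wild character varieties}\label{sec:background}

For tame character varieties the expected answer is that only the conjugacy classes of the boundary monodromies are conserved. For compact structure groups this follows from the ergodicity theorems of Goldman~\cite{Go97} (for $\mathrm{SU}(2)$) and Pickrell--Xia~\cite{PX} (for any group, in genus at least two); see~\cite{Ba} for recent work on Zariski-dense orbits. For $\mathrm{SL}_2(\C)$ on the four-punctured sphere, the case of Painlev\'e VI, Cantat and Loray~\cite{CL} proved a finer statement. Except for the Picard parameters, the Zariski closure of the action, in the sense of Malgrange~\cite{Ma}, is the whole area-preserving pseudogroup.

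In the wild setting the actions were constructed by Boalch~\cite{B02,B14}, building on Jimbo--Miwa--Ueno~\cite{JMU}. New braidings arise by deforming the irregular type at a fixed pole. They form the \emph{local wild mapping class group} (WMCG), which was shown in~\cite{DRT} to be a product of fundamental groups of hyperplane complements, governed in classical types by a fission tree. Nonpure, twisted and global versions of the groups appear in~\cite{DR,BDR,DRY,DRT2}.

Much less is known about the dynamics. A generic pole of order two gives the action of De Concini--Kac--Procesi on the dual Poisson--Lie group~\cite{DKP,B02}. For $\GL_3$ the Fourier--Laplace transform identifies this with the dynamics of Painlev\'e VI~\cite{B05}, so that~\cite{CL} applies. For the other Painlev\'e equations the mapping class group is too small to be transitive, and Paul--Ramis~\cite{PR} and Klime\v{s}~\cite{Kl} study its enlargement by nonlinear Stokes operators. We know of no earlier determination of the first integrals for general structure groups, pole orders or nongeneric irregular types.

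\subsection{Main results and layout of the paper}\label{sec:results}

Fix a connected complex reductive group $G$, a maximal torus $T$ with Lie algebra $\mf t$, and an irregular type
\[
 Q=\sum_{k=1}^p A_kz^{-k},\qquad A_k\in\mf t .
\]
Let $H_k$ be the centraliser of $A_k,\dots,A_p$, so that $H:=H_1\subseteq\dots\subseteq H_{p+1}=G$. The pure local WMCG $\Gamma_Q$ acts on the \emph{fission space} $\mc A(Q)$, which is the local building block of wild character varieties (cf.~\S\ref{sec:stokes}). A point of $\mc A(Q)$ has a monodromy $\mu\in G$ and a formal monodromy $h\in H$. Multiplying $h$ by the Stokes factors of level less than $k$ gives a \emph{partial monodromy} $h_k\in H_k$.

A \emph{block} is a pair $b=(k,\mf s)$, where $\mf s$ is a simple ideal of $\mathrm{Lie}(H_{k+1})$ not contained in $\mathrm{Lie}(H_k)$. Let $L_b$ be the adjoint group of $\mf s$, and $M_b\subsetneq L_b$ the image of $H_k$. The \emph{corank} of $b$ is the dimension of the centre of $M_b$. Each block has its own space $\mc S_b$ of Stokes data and its own factor $\Gamma_b$ of $\Gamma_Q$ (cf.~\S\ref{sec:fission}). In type $A$ the blocks are the nodes of the fission tree with at least two children. A node with $c+1$ children has corank $c$, and $\Gamma_b$ is the pure braid group $\PB_{c+1}$.

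A \emph{virtual first integral} is an $H$-invariant rational function whose $\Gamma_Q$-orbit is finite. Our first result lists all of them.

\begin{mainthm}[cf.~\S\ref{sec:levels}]\label{thm:integrals}
The virtual first integrals on $\mc A(Q)$ are exactly the $H$-invariant rational functions which are algebraic over the field generated by:
\begin{enumerate}
\item[(I1)] the functions of the monodromy $\mu\in G$;
\item[(I2)] the class functions of the partial monodromies $h_k\in H_k$, for $1\le k\le p$;
\item[(I3)] the $M_b$-invariant rational functions on $\mc S_b$, for the blocks $b$ of corank one.
\end{enumerate}
For very general $x\in\mc A(Q)$, the closure of the $(\Gamma_Q\times H)$-orbit of $x$ contains the irreducible component through $x$ of the common level set of these functions.
\end{mainthm}

Thus a block of corank one is frozen, and a block of higher corank conserves only two conjugacy classes. For the latter blocks we prove a stronger statement. Call an element $h$ of a maximal torus of $L_b$ \emph{nonresonant} if the roots of $L_b$ take pairwise distinct values on it; this is a Zariski-open condition. Let $P$ be the Poisson variety of Stokes data of the block with formal monodromy $h$, taken modulo the torus. Let $\Fr_n(P)$ be the variety of $n$-jets of local coordinate systems on $P$, with $\Fr_0(P)=P$.

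\begin{mainthm}[cf.~\S\ref{sec:block}]\label{thm:jets}
Let $b$ be a block of corank at least two, of any level, and let $h$ be nonresonant. For every $n\ge0$, every $\Gamma_b$-invariant rational function on $\Fr_n(P)$ is constant along all local Hamiltonian flows of $P$.
\end{mainthm}

So no algebraic geometric structure distinguishes the discrete group $\Gamma_b$ from the pseudogroup of all Hamiltonian transformations. For instance, no proper subdistribution of the symplectic foliation is invariant (Cor.~\ref{cor:primitive}). For $\mf{sl}_3$ in level one this is a generic form of the theorem of Cantat--Loray.

The quotient of $\mc A(Q)$ by $G\times H$ is the wild character variety of the sphere with irregular type $Q$ at one point and a tame pole at another. Here Thm.~\ref{thm:integrals} gives a sharp criterion for density.

\begin{maincor}[cf.~\S\ref{sec:levels}]\label{cor:density}
Suppose that $G$ is simple, and that the general symplectic leaf of this variety is not a point. Then very general $\Gamma_Q$-orbits are Zariski dense in their leaves if and only if $Q$ has a single level and the centre of $H$ has dimension at least two.
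\end{maincor}

Finally, take a wild Riemann surface of genus $g$ with $m\ge1$ poles, where $(g,m)\ne(0,1)$. Consider any irreducible component of its wild character variety on which the underlying $G$-local system is generic.

\begin{mainthm}[cf.~\S\ref{sec:global}]\label{thm:global}
\leavevmode
\begin{enumerate}
\item The virtual first integrals of the product of the local WMCGs are the functions algebraic over the invariants of the underlying local system, together with \textup{(I2)} and \textup{(I3)} at every pole.
\item If $g\ge2$, the virtual first integrals of the global WMCG are the functions algebraic over the class functions of the local monodromies, together with \textup{(I2)} and \textup{(I3)} at every pole.
\end{enumerate}
\end{mainthm}

In particular, suppose that $g\ge 2$, that $G$ is simple of rank at least two, and that all leading coefficients are regular semisimple. Then very general orbits are Zariski dense in their symplectic leaves.

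The proofs take place at one point, where all Stokes factors are trivial. There $\Gamma_b$ acts linearly through an abelian group, which by itself leaves many invariants. The commutators, however, have nonzero quadratic terms. We show that these are the Hamiltonian fields of cubic monomials attached to triangles of roots (\S\S\ref{sec:triangles}--\ref{sec:near}). We then show that these cubics generate, under Poisson brackets, all jets of torus-invariant functions (\S\ref{sec:lie}). No classification of root systems is used, so the noncrystallographic factors found in~\cite{DRT} are included.

Several ideas come from elsewhere. Bounding first integrals by leading terms at a fixed point is Ziglin's method~\cite{Zi}, and the use of higher-order terms follows Morales-Ruiz--Ramis--Sim\'o~\cite{MRS}. Taking quadratic terms of commutators imitates the Johnson homomorphism~\cite{Jo}. The passage from Dehn twists to torus actions is Goldman's~\cite{Go97}.

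\subsubsection*{Conventions}

Varieties are complex and closures are Zariski closures, unless otherwise stated. ``Very general'' means outside a countable union of proper closed subvarieties. The value of a root $\beta$ on a torus element $h$ is written $h^\beta$. All irregular types are untwisted. The cases that we do not treat are listed in \S\ref{sec:outlook}.

\subsection{An example in type A}\label{sec:example}

Take $G=\GL_4$ and $Q=A_2z^{-2}+A_1z^{-1}$ with $H=T$, on the sphere with one further tame pole.

First let $A_2=\diag(a,a,a,a')$. The root of the fission tree has two children, one of which has three children. The symplectic leaves have dimension $12$. The ternary node contributes a cubic surface, which is filled by the orbits. The binary node contributes $6$ first integrals, and the eigenvalues of $h_2\in\GL_3\times\GL_1$ contribute $2$ more. Very general orbit closures have dimension $4$.

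Now let $A_2=\diag(a,a,a',a'')$. The root has three children, one of which has two children. The leaves have dimension $16$, and there is just one first integral on them, the trace of the $2\times2$ block of $h_2$. Very general orbit closures are hypersurfaces.

In both cases $\Gamma_Q\simeq\PB_2\times\PB_3$. So the dynamics depend on the tree, and not only on the abstract group.

\section{Braiding of Stokes data}\label{sec:stokes}

We recall the action, following~\cite[\S\S7,~10]{B14}.

The \emph{level} of a root $\beta$ is the pole order of $\beta\circ Q$. The roots of $H_k$ are those of level less than $k$. The space of admissible deformations of $Q$ is a product $\prod_k\mathbf B_k$, where $\mathbf B_k$ consists of the central elements of $\mathrm{Lie}(H_k)$ on which no root of level $k$ vanishes~\cite[\S\S2--4]{DRT}. Hence $\Gamma_Q=\prod_k\Gamma_k$, with $\Gamma_k=\pi_1(\mathbf B_k,A_k)$.

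A root $\beta$ of level $k\geq1$ \emph{supports} the direction $\theta\in\R$ if $\beta(A_k)e^{-ik\theta}\in\R_{<0}$. Such directions are called \emph{singular}. The roots of level $k$ supporting $\theta$ define a unipotent group $\Sto^k_\theta\subseteq H_{k+1}$, which is normalised by $H_k$. The Stokes group at $\theta$ is $\Sto_\theta=\Sto^1_\theta\cdots\Sto^p_\theta$, and this factorisation is unique.

\begin{definition}
A \emph{Stokes datum} is an element $h\in H$, with a family $S=(S_\theta)_{\theta\in\R}$ such that $S_\theta\in\Sto_\theta$ and $S_{\theta+2\pi}=h^{-1}S_\theta h$. The \emph{fission space} $\mc A(Q)$ is the variety of triples $(C,h,S)$, where $C\in G$ and $(h,S)$ is a Stokes datum.
\end{definition}

Fix a nonsingular base direction $\theta_0$. Let $\theta_1<\dots<\theta_s$ be the singular directions in $(\theta_0,\theta_0+2\pi)$, and put $S_i=S_{\theta_i}$. The monodromy is
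\[
 \mu=C^{-1}hS_s\cdots S_1C .
\]
The group $G\times H$ acts by $(g,u)\cdot(C,h,S)=(uCg^{-1},uhu^{-1},uSu^{-1})$.

Along an admissible deformation, $h$ is constant and the other data follow two rules.
\begin{enumerate}
\item[(B1)] Under a small deformation, a singular direction $\theta$ breaks into nearby directions $\theta'$. The new factors $S'_{\theta'}$ are determined by $S_\theta=\prod S'_{\theta'}$, with $\theta'$ decreasing from left to right.
\item[(B2)] The element $C$ is constant, except that it becomes $S_1C$ when $\theta_1$ crosses $\theta_0$. The list $(S_1,\dots,S_s)$ then becomes $(S_2,\dots,S_s,h^{-1}S_1h)$.
\end{enumerate}

We use the following results of Boalch~\cite[\S7, Thms.~10.2 and~10.4]{B14}. The variety $\mc A(Q)$ is a quasi-Hamiltonian $(G\times H)$-space with moment map $(\mu,h^{-1})$. The rules above define an action of $\Gamma_Q$ by automorphisms of this structure. Consequently $\Gamma_Q$ acts by Poisson automorphisms on the quotient by $G\times H$. Where stabilisers are finite, the symplectic leaves of the quotient are obtained by fixing the conjugacy classes of $\mu$ and $h$ (cf.~\cite{AMM,AKM}).

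\section{Fission and blocks}\label{sec:fission}

\subsection{Sorting by level}

In the word $S_s\cdots S_1$, factor each $S_i$ as $S_i^1\cdots S_i^p$. Put $B^k_i=v^{-1}S^k_iv$, where $v\in H_k$ is the ordered product of all factors of level less than $k$ which stand to the right of $S_i^k$. Then $B^k_i\in\Sto^k_{\theta_i}$, and
\[
 S_s\cdots S_1=(B^1_s\cdots B^1_1)\cdots(B^p_s\cdots B^p_1).
\]
This is an invertible change of coordinates (cf.~\cite[\S7.2]{B14}). Define the partial monodromies by
\[
 h_1=h,\qquad h_{k+1}=h_kB^k_s\cdots B^k_1 .
\]
Then $(h_k,B^k)$ is a Stokes datum for the irregular type $A_kz^{-k}$ in the group $H_{k+1}$, and $\mu=C^{-1}h_{p+1}C$. Each map $h_k\colon\mc A(Q)\to H_k$ is dominant, since it is submersive at the trivial datum.

\begin{lemma}\label{lem:levels}
An element of $\Gamma_k$ fixes $(h_j,B^j)$ for $j<k$, and acts on $(h_k,B^k)$ by the rules for $A_kz^{-k}$. Moreover there is $u\in H_{k+1}$, depending on the point, such that $C$ becomes $uC$ and $(h_j,B^j)$ is conjugated by $u$ for all $j>k$.
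\end{lemma}

\begin{proof}
Consider (B1). Sort the product $S_i=\prod S'_{\theta'}$ by level, as above. By uniqueness of the factorisation in $\Sto_{\theta_i}$, its part of level $j$ is $S^j_i$. When the whole word is sorted, all the factors in this part are further conjugated by the same element $v$ as $S^j_i$. So $B^j_i$ is the product of the new factors of level $j$ near $\theta_i$. This is (B1) for each level separately.

Only directions of level $k$ move, so in (B2) we have $S_1=B^k_1$. The factors of lower level do not change. The new leftmost factor is $h^{-1}S_1h$, and sorting turns it into $h_k^{-1}B^k_1h_k$. This is (B2) for level $k$. For a factor of higher level, $v$ is replaced by $vS_1^{-1}$, so that the sorted factor is conjugated by $S_1$. So are $h_{k+1},\dots,h_{p+1}$.
\end{proof}

\subsection{Twists}

Let $1\le k\le p+1$, and let $t\in H_k$ commute with $h_k$. The \emph{twist by $t$} fixes $h$ and $B^j$ for $j<k$, conjugates $B^j$ by $t$ for $j\ge k$, and replaces $C$ by $tC$. Let $\vartheta_k$ be the automorphism of $\mc A(Q)$ which twists every point by its own $h_k$.

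\begin{lemma}\label{lem:twist}
On $H$-invariant functions, $\vartheta_k$ acts as an element of $\Gamma_Q$.
\end{lemma}

\begin{proof}
The map $\vartheta_1$ preserves every $H$-orbit. Let $\zeta_k\in\Gamma_k$ be the loop $e^{-ik\varphi}A_k$, for $0\le\varphi\le2\pi$. It turns the directions of level $k$ once around the circle. By Lem.~\ref{lem:levels} it conjugates $B^k$ by $h_k^{-1}$, with $u=B^k_s\cdots B^k_1=h_k^{-1}h_{k+1}$. Hence $\vartheta_{k+1}=\vartheta_k\circ\zeta_k$.
\end{proof}

\subsection{Blocks}\label{sec:blocks}

For a block $b=(k,\mf s)$, project $A_k$ to $\mf s$, and let $\mc S_b$ be the variety of Stokes data for the resulting irregular type of level $k$ in $L_b$. Projecting $(h_k,B^k)$ gives a dominant map $\mc A(Q)\to\mc S_b$. Thus
\[
 K_b:=\C(\mc S_b)^{M_b}
\]
is a subfield of $\C(\mc A(Q))^H$. The space $\mathbf B_k$ is the product of a vector space and of the deformation spaces of the blocks of level $k$. Hence $\Gamma_Q=\prod_b\Gamma_b$.

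By Lem.~\ref{lem:levels}, $\Gamma_Q$ fixes the functions (I1) and (I2), and it acts on $K_b$ through the factor $\Gamma_b$. If $b$ has corank one, then $\Gamma_b\simeq\Z$ is generated by a rotation of the coefficient. The $k$-th power of this generator conjugates a Stokes datum by the inverse of its formal monodromy, so it is trivial on $K_b$. Therefore \emph{a subgroup of finite index of $\Gamma_Q$ fixes all the functions \textup{(I1)--(I3)}}.

\section{General results}\label{sec:general}

We need three facts about group actions. The first is a form of Artin's lemma.

\begin{lemma}\label{lem:descent}
Let a group $\Gamma$ act on a field $\F$. Let $K\subseteq\F$ be a stable subfield, and $K'\subseteq\F^\Gamma$ a subfield. If $f\in\F^\Gamma$ is algebraic over $KK'$, then it is algebraic over $K^\Gamma K'$.
\end{lemma}

\begin{proof}
A shortest $K$-linear relation among elements of $\F^\Gamma$, normalised to have a coefficient $1$, has invariant coefficients. So $K$ and $\F^\Gamma$ are linearly disjoint over $K^\Gamma$. Hence $KK'$ and $\F^\Gamma$ are linearly disjoint over $K^\Gamma K'$. Apply this to the powers of $f$.
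\end{proof}

The second is due to Amerik--Campana~\cite{AC} and Bell--Ghioca--Reichstein~\cite{BGR}. We recall the argument.

\begin{lemma}\label{lem:orbits}
Let a countable group $\Gamma$ act on an irreducible affine variety $X$. For very general $x$, the closure of $\Gamma x$ contains the irreducible component through $x$ of the level set of $\C(X)^\Gamma$.
\end{lemma}

\begin{proof}
Define everything over a countable algebraically closed field $k_0$, and let $x$ be generic over $k_0$. The orbit closure $Z$ has a smallest field of definition $K$ over $k_0$, and $K\subseteq k_0(x)\simeq k_0(X)$. The automorphism of $k_0(x)$ sending $x$ to $\gamma x$ permutes the points of the orbit. So it preserves the ideal of $Z$, and fixes $K$ pointwise. Thus $K$ consists of invariants. As $Z$ contains the locus of $x$ over $K$, its dimension at $x$ is at least $\dim X-\trdeg\C(X)^\Gamma$. It lies in the level set, which is smooth of this dimension at $x$.
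\end{proof}

The lemma also applies to $\Gamma_Q\times H$, after replacing $H$ by a countable dense subgroup.

The third fact is a version of Ziglin's argument. An automorphism of a vector space which fixes $0$ and is tangent to the identity has the form $x\mapsto x+X_2(x)+O(3)$. We call the vector field $X_2$ its \emph{quadratic part}.

\begin{lemma}\label{lem:ziglin}
Let $\Gamma$ act on a vector space $W$ by polynomial automorphisms fixing $0$, and let $K$ be a field of invariant rational functions. Consider the Lie algebra generated by the quadratic parts of the elements of $\Gamma$ tangent to the identity, and by the linear vector fields annihilating $K$. If its values at some point span a space of dimension $\rho$, then $\trdeg K\le\dim W-\rho$.
\end{lemma}

\begin{proof}
Let $\mf d$ be the Lie algebra of formal vector fields at $0$ annihilating $K$. Let $\mf d_j$ be the space of parts of degree $j$ of those elements of $\mf d$ which have no terms of lower degree. Then $\bigoplus_j\mf d_j$ is a Lie algebra.

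If $\gamma$ is tangent to the identity, then $\gamma^*=\exp X$ for a formal vector field $X=X_2+O(3)$. For $f_1/f_2\in K$ we have $f_2\exp(nX)f_1=f_1\exp(nX)f_2$ for all $n\in\Z$. Every Taylor coefficient of this identity is polynomial in $n$. Differentiating at $n=0$ gives $X(f_1/f_2)=0$. So $X_2\in\mf d_2$.

It follows that there are $\rho$ homogeneous elements of $\bigoplus_j\mf d_j$ with a nonzero $\rho\times\rho$ minor. This minor is the lowest term of the corresponding minor of their lifts to $\mf d$. The lifts are therefore independent over the fraction field of the ring of formal series, and they annihilate the differentials of the elements of $K$.
\end{proof}

\section{Triangles of roots}\label{sec:triangles}

\emph{From here to the end of \S\ref{sec:block} we work with one block, of level $r$.} We drop the index $b$. Thus $L$ is adjoint and simple, with Lie algebra $\mf l$ and rank $\ell$, and $M\subsetneq L$ is a Levi subgroup. We now write $T\subseteq M$ for the maximal torus, $\Phi\supset\Phi_M$ for the root systems, and $\mf z$ for the centre of $\mathrm{Lie}(M)$. Put $\Psi=\Phi\setminus\Phi_M$. Then
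\[
 \Gamma=\pi_1(\mf z_{\mathrm{reg}},A),\qquad \mf z_{\mathrm{reg}}=\mf z\setminus\textstyle\bigcup_{\beta\in\Psi}\ker\beta .
\]
The root vectors $e_\beta$, for $\beta\in\Psi$, generate a subalgebra normalised by $M$. It is an ideal, so it equals $\mf l$. In particular $\Psi$ spans $\mf t^*$.

Fix a nonresonant $h\in T$. Then $h^\beta\neq1$ for all roots, and the centraliser of $h$ in $L$ is $T$. Two roots of $\Psi$ are \emph{parallel} if their restrictions to $\mf z$ are proportional.

\begin{definition}
A \emph{mode} is a pair $a=(\beta_a,\lambda_a)\in\Psi\times\C^*$ with $\lambda_a^r=h^{-\beta_a}$. We view modes as elements of the group $\Hom(T,\C^*)\times\C^*$, written additively. A \emph{triangle} is a set $\tau=\{a,a',a''\}$ of modes with sum zero, whose roots are pairwise nonparallel.
\end{definition}

Let $\Omega$ be the set of modes, and $N=|\Omega|=r|\Psi|$. By nonresonance, $\lambda_a\ne1$ and $\lambda_a$ determines $a$.

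\begin{proposition}\label{prop:triangles}
Suppose that $\dim\mf z\ge2$.
\begin{enumerate}
\item Every mode lies in a triangle. Any two triangles are joined by a chain of triangles in which consecutive terms share a mode, up to sign.
\item Let $\phi\colon\Omega\to\C$ be odd, with s%
um zero on every triangle. Then $\phi(a)=\beta_a(t)$ for some $t\in\mf t$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first prove the same statements for \emph{root triangles}, that is, triples of pairwise nonparallel roots of $\Psi$ with sum zero. We start with two observations.

(a) \emph{Let $\beta\in\Psi$, and let $\eta$ be a root which lies in $\Phi_M$ or is parallel to $\beta$. Then there is $\delta\in\Psi$, not parallel to $\beta$, with $\eta+\delta\in\Phi$.}
Let $U$ be the span of the roots not orthogonal to $\eta$. If a root $\epsilon$ is orthogonal to $\eta$ but not to $U$, its reflection preserves $U$ and moves it nontrivially, so $\epsilon\in U$. Thus every root lies in $U$ or in $U^\perp$, and $U=\mf t^*$ by irreducibility. As $\dim\mf z\geq 2$, some root $\delta$ with $(\delta,\eta)<0$ has restriction outside the line $\C\beta|_{\mf z}$. This proves (a). Taking $\eta=\beta$ shows that $\beta$ lies in a root triangle.

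(b) \emph{Let $\beta,\beta'\in\Psi$ be parallel with $\eta=\beta+\beta'\in\Phi$, and let $\delta$ be any root as in \textup{(a)}. After possibly exchanging $\beta$ and $\beta'$, the triples
\[
 \{\beta',\,\delta,\,-\beta'-\delta\},\qquad\{\beta,\,\beta'+\delta,\,-\eta-\delta\}
\]
are root triangles.} This follows from the Jacobi identity, since $[[e_\beta,e_{\beta'}],e_\delta]\ne0$.

Consider the equivalence relation on $\Psi$ generated by $\beta\sim-\beta$ and by membership of a common root triangle. If $[e_\beta,e_{\beta'}]\ne0$ then $\beta\sim\beta'$. This is clear for nonparallel or opposite roots, and otherwise follows from (b). So distinct classes generate commuting subalgebras. Together these generate the simple algebra $\mf l$, so there is only one class.

Next let $\phi\colon\Psi\to\C$ be odd, with sum zero on every root triangle. In the situation of (b),
\begin{equation}\label{eq:additive}
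 \phi(\eta+\delta)-\phi(\delta)=\phi(\beta)+\phi(\beta').
\end{equation}
If $\eta\in\Psi$ the left side is $\phi(\eta)$. So $\phi$ is additive on all sums of two roots within $\Psi$.

For $\eta\in\Phi_M$ define $\phi(\eta)=\phi(\eta+\delta)-\phi(\delta)$, using any $\delta\in\Psi$ with $\eta+\delta\in\Phi$. Applying~\eqref{eq:additive} to the parallel pair $(\eta+\delta,-\delta)$ shows that nonparallel choices of $\delta$ give the same value. By (a), two parallel choices can be compared through a third one. The extended function is odd, and is additive whenever exactly one of the three roots involved lies in $\Phi_M$.

Finally let $\eta=\eta_1+\eta_2$ in $\Phi_M$, and choose $\delta\in\Psi$ with $\eta+\delta\in\Phi$. By the Jacobi identity we may assume $\eta_2+\delta\in\Phi$. Then $\phi(\eta)=\phi(\eta_1)+\phi(\eta_2)$ by telescoping. So $\phi$ is additive on $\Phi$, and it is linear by induction on the height.

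We now pass to modes. Arbitrary modes over two vertices of a root triangle extend uniquely to a triangle. This gives (1). For (2), fix a mode $a$ over one vertex, and average the relation $\phi(a)+\phi(a')+\phi(a'')=0$ over the $r$ modes $a'$ above a second vertex. Then $a''$ runs over all modes above the third. So $\phi(a)$ depends only on $\beta_a$, and the statement for roots applies.
\end{proof}

\section{Braiding near trivial Stokes data}\label{sec:near}

\subsection{Coordinates and the linear action}

Let $V$ be the variety of Stokes data with formal monodromy $h$. Choose a positive system, which gives subsets $\Psi^+\subset\Psi$ and $\Omega^+\subset\Omega$. Identify $\mf t$ with $\mf t^*$ by the Killing form, and normalise $[e_\beta,e_{-\beta}]=\beta$.

The directions supported by $\beta$ form a coset of $\frac{2\pi}r\Z$. List them in increasing order as $\theta_\beta(j)$, $j\in\Z$, in such a way that $\theta_{-\beta}(j)=\theta_\beta(j)+\pi/r$ for $\beta\in\Psi^+$. Let $x_\beta(j)$ be the coefficient of $e_\beta$ in $\log S_{\theta_\beta(j)}$. Since $x_\beta(j+r)=h^{-\beta}x_\beta(j)$, there is a unique expansion
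\[
 x_\beta(j)=\sum_{a\,:\,\beta_a=\beta}\lambda_a^j\,x_a .
\]
The functions $x_a$ identify $V$ with $\C^\Omega$. The torus $T$ acts linearly, with weight $\beta_a$ on the coordinate $x_a$. The group $\Gamma$ acts by polynomial automorphisms fixing $0$.

\begin{lemma}\label{lem:linear}
The linear part of $\gamma\in\Gamma$ multiplies $x_a$ by $\lambda_a^{-w}$, where $w$ is the winding number of $\beta_a(A)$ around $0$ along $\gamma$. In particular, the elements of $[\Gamma,\Gamma]$ are tangent to the identity.
\end{lemma}

\begin{proof}
By the Baker--Campbell--Hausdorff formula, rule (B1) reads
\begin{equation}\label{eq:bch}
 \log S_\theta=\sum_{\theta'}\log S'_{\theta'}+\frac12\sum_{\theta'>\theta''}[\log S'_{\theta'},\log S'_{\theta''}]+O(3).
\end{equation}
To first order, the coefficient attached to a moving direction is constant. Along $\gamma$, the direction $\theta_{\beta_a}(j)$ moves to $\theta_{\beta_a}(j+w)$.
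\end{proof}

\subsection{The monodromy to second order}

For $x\in V$ near $0$, the element $hS_s\cdots S_1$ is conjugate to $h\exp\xi(x)$, for a unique holomorphic germ $\xi\colon(V,0)\to(\mf t,0)$. This germ is $\Gamma$-invariant. For $a\in\Omega^+$ put
\[
 \kappa_a=\frac{r\lambda_a}{1-\lambda_a}\neq0,\qquad \kappa_{-a}=-\kappa_a .
\]
For every mode $a$ put $y_a=\kappa_ax_ax_{-a}$, so that $y_{-a}=-y_a$.

\begin{lemma}\label{lem:moment}
One has $\xi=\mom+O(3)$, where $\mom=\sum_{a\in\Omega^+}y_a\beta_a$. In particular the class of the monodromy defines a dominant map $V\to L/\!/L$, in any corank.
\end{lemma}

\begin{proof}
Near the identity, every element of $L$ is uniquely of the form $\exp(Y)t$, with $t\in T$ and $Y$ in the sum of the root spaces. Choose $u_0=\exp Y_0$ of this kind, with $u_0^{-1}hS_s\cdots S_1u_0=h\exp\xi$. Define $u_i=\exp Y_i$ and $t_i\in T$ by $S_iu_{i-1}=u_it_i$. Then $u_s=h^{-1}u_0h$ and $\xi=\sum_i\log t_i$. With $X_i=\log S_i$, we have
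\[
 Y_i=Y_{i-1}+X_i+O(2),\qquad \log t_i=\tfrac12[X_i,Y_{i-1}]_{\mf t}+O(3).
\]
The first recursion and the relation $u_s=h^{-1}u_0h$ determine $Y$ to first order. Its components along $\Phi_M$ vanish. Between $\theta_\beta(j)$ and $\theta_\beta(j+1)$, its coefficient along $e_\beta$ is $\sum_{\beta_a=\beta}\lambda_a^{j+1}x_a/(\lambda_a-1)$.

Let $a=(\beta,\lambda)$ and $a'=(-\beta,\lambda')$, with $\beta\in\Psi^+$. The directions $\theta_\beta(j)$ and $\theta_{-\beta}(j)$ together contribute
\[
 \frac12(\lambda\lambda')^j\Bigl(\frac1{\lambda'-1}-\frac\lambda{\lambda-1}\Bigr)x_ax_{a'}\,\beta
\]
to $\xi$. As $(\lambda\lambda')^r=1$, the sum over $j$ modulo $r$ vanishes unless $a'=-a$. In that case it equals $y_a\beta$. The last assertion holds because $\Psi$ spans.
\end{proof}

Give $V$ the constant Poisson bracket with $\{x_{-a},x_a\}=1/\kappa_a$, all other brackets of coordinates being zero. Then $\{y_a,x_{\pm a}\}=\pm x_{\pm a}$, and $\mom$ is a moment map for $T$. For a triangle $\tau$ put
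\[
 E_\tau=\prod_{a\in\tau}x_a .
\]

\subsection{Commutators}

The next computation is the heart of the paper.

\begin{proposition}\label{prop:commutators}
For every triangle $\tau$, the Hamiltonian vector field of $E_\tau$ lies in the span $\mf q$ of the quadratic parts of the elements of $[\Gamma,\Gamma]$.
\end{proposition}

\begin{proof}
Write $\tau=\{a,a',-c\}$, so that $c=a+a'$. Put $\beta=\beta_a$ and $\beta'=\beta_{a'}$.

\emph{Step 1: some element of $\mf q$ involves the monomial field $x_ax_{a'}\,\partial/\partial x_c$.}
Set all coordinates other than $x_a,x_{a'},x_c$ to zero, and work modulo cubic terms. Under transport the other coordinates remain $O(2)$. They do not affect our three coordinates, because linear parts are diagonal. Among the sums of two of the roots $\beta,\beta',\beta+\beta'$, only that of the first two is again in this list. Hence, by~\eqref{eq:bch}, transport along a path induces a map
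\[
 (x_a,x_{a'},x_c)\longmapsto(s\,x_a,\ s'x_{a'},\ s''x_c+\epsilon\,x_ax_{a'}),
\]
and these maps compose when paths are composed.

A term $x_ax_{a'}$ is created only when $\beta$ and $\beta'$ support a common direction, that is, when $\beta(A)/\beta'(A)\in\R_{>0}$. At such a point $\beta$, $\beta'$ and $\beta+\beta'$ support exactly the same directions. A transversal crossing reverses the order of the directions of $\beta$ and $\beta'$. So, at each of these directions, the component of $\log S$ along $e_{\beta+\beta'}$ changes by $\pm[e_\beta,e_{\beta'}]$ times the product of the coefficients of $e_\beta$ and $e_{\beta'}$. From one direction to the next, this product is multiplied by $\lambda_a\lambda_{a'}=\lambda_c$. Therefore one crossing adds a \emph{nonzero} multiple of $x_ax_{a'}$ to $x_c$.

As $\beta$ and $\beta'$ are not parallel, there is an affine line in $\mf z$, meeting $\mf z_{\mathrm{reg}}$, on which $\beta'=1$ and $u=\beta$ is a coordinate. It meets the root hyperplanes in finitely many points, including $u=0$ and $u=-1$. Move the base point to this line, with $\operatorname{Im}u>0$. This only rescales the coefficients of quadratic parts. Let $\gamma_0$ and $\gamma_1$ be small loops around $u=0$ and $u=-1$, joined to the base point within the upper half-plane. The first crosses $\R_{>0}$ once, and the second does not meet it. So they induce
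\[
 (\lambda_a^{-1}x_a,\ x_{a'},\ x_c+\epsilon\,x_ax_{a'})\qquad\text{and}\qquad(x_a,\ x_{a'},\ \lambda_c^{-1}x_c),
\]
with $\epsilon\ne0$. Since $\lambda_c\ne1$, these maps do not commute. Their commutator proves Step~1.

\emph{Step 2: isolating the triangle.}
The space $\mf q$ is stable under the linear parts of $\Gamma$, which are diagonal. So it is the direct sum of its eigenspaces. The meridians of the distinct root hyperplanes form a basis of $H_1(\mf z_{\mathrm{reg}},\Z)$. By Lem.~\ref{lem:linear}, a meridian multiplies a monomial field $x_{a_1}x_{a_2}\,\partial/\partial x_{-a_3}$ by the product of those $\lambda_{a_i}^{-1}$ for which $\beta_{a_i}$ defines its hyperplane.

The character of the monomial in Step~1 is nontrivial on three distinct meridians. Its values there are the inverses of $\lambda_a,\lambda_{a'},\lambda_{-c}$, and these numbers determine the modes. So a monomial field has this character only if $\{a_1,a_2,a_3\}=\tau$. Hence $\mf q$ contains a nonzero field
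\[
 X=\sum_{d\in\tau}\epsilon_d\,\frac{E_\tau}{x_d}\,\frac{\partial}{\partial x_{-d}} .
\]

\emph{Step 3: this field is Hamiltonian.}
For $\gamma\in[\Gamma,\Gamma]$, the cubic terms of the identity $\xi\circ\gamma=\xi$ say that the quadratic part of $\gamma$ annihilates $\mom$. Therefore
\[
 0=X(\mom)=E_\tau\sum_{d\in\tau}\epsilon_d\kappa_d\,\beta_d .
\]
Up to a scalar, the only linear relation among the three roots is that their sum is zero. So $\epsilon_d\kappa_d$ does not depend on $d$, and $X$ is a nonzero multiple of $\{\,\cdot\,,E_\tau\}$.
\end{proof}

\section{The Lie algebra of triangles}\label{sec:lie}

Assume now that $\dim\mf z\ge2$. Let $\mf p\subseteq\C[V]^T$ be the Lie algebra generated by the cubics $E_\tau$ under the Poisson bracket. Products of functions are not allowed, so $\mf p$ is a priori small.

Let $V^\circ\subset V$ be the open set where all $x_a$ are nonzero. It has coordinates $(x_a,y_a)_{a\in\Omega^+}$. For $\nu\in\Z^{\Omega^+}$ write $x^\nu$ for the Laurent monomial, and put $\partial_\nu=\sum\nu_a\,\partial/\partial y_a$. The monomials $x^\nu$ commute with each other, and $\{f(y),x^\nu\}=(\partial_\nu f)\,x^\nu$. The quotient $P_0=V^\circ/T$ is smooth, with coordinates given by the $y_a$ and the $T$-invariant monomials. It is a Poisson variety of dimension $N-\ell$ and constant rank $N-2\ell$.

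\begin{proposition}\label{prop:dense}
At a general point of $P_0$, every jet of a function is the jet of an element of $\mf p$.
\end{proposition}

\begin{proof}
Choose a point at which the numbers $y_a$, for $a\in\Omega$, are pairwise distinct. Let $\bar{\mf p}$ be the closure of $\mf p$ in the completed local ring, for the adic topology. It is a Lie algebra. Let $\mc O$ be the subring of formal series in the variables $y$ at this point.

View a triangle $\tau$ as a vector of $\Z^{\Omega^+}$, by adding up its modes with the convention that $-a$ is minus the basis vector of $a$. Then $\partial_\tau y_a=1$ for $a\in\tau$, and $E_\tau$ is $x^\tau$ times a unit of $\mc O$. The product $E_\tau E_{-\tau}$ is a nonzero multiple of $Y_\tau=\prod_{a\in\tau}y_a$. For $f,f'\in\mc O$ we get
\begin{equation}\label{eq:brackets}
 \{fE_\tau,E_{-\tau}\}=\mathrm{const}\cdot\partial_\tau(fY_\tau),\qquad\{f',fE_\tau\}=(\partial_\tau f')\,fE_\tau ,
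\end{equation}
with a nonzero constant.

Let $\mc E_\tau=\{f\in\mc O: fE_\tau\in\bar{\mf p}\}$, and let $\mc B_\tau$ be the set of $f\in\mc O$ with $f\mc E_\tau\subseteq\mc E_\tau$. Then $\mc B_\tau$ is a closed subalgebra of $\mc O$. It is contained in $\mc E_\tau$, because $1\in\mc E_\tau$. By~\eqref{eq:brackets}, for any triangles $\tau$ and $\tau'$,
\begin{equation}\label{eq:multiplier}
 f\in\mc B_\tau\quad\Longrightarrow\quad\partial_{\tau'}\partial_\tau(fY_\tau)\in\mc B_{\tau'} .
\end{equation}

\emph{Step 1: $y_a\in\mc B_\tau$ for $a\in\tau$.}
Let $s$ be the mean of the three variables $y_a$. Write $Y_\tau=s^3+e_2s+e_3$, where $e_2,e_3$ are the elementary symmetric functions of the differences $y_a-s$. Then $\partial_\tau s=1$ and $\partial_\tau e_i=0$. Apply~\eqref{eq:multiplier} with $\tau'=\tau$ and, successively, $f=1,s,s^2$. We find that $\mc B_\tau$ contains
\[
 6s,\qquad12s^2+2e_2,\qquad20s^3+6e_2s+2e_3 .
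\]
So it contains $s,e_2,e_3$. As the three values $y_a$ are distinct, these functions are local coordinates on the space of the $y_a$. The claim follows because $\mc B_\tau$ is closed.

\emph{Step 2: $\mc B_\tau=\mc O$.}
Suppose that $a\in\tau$, that $\pm a\in\tau'$, and that $y_d\in\mc B_\tau$ for some mode $d\neq\pm a$. Then $\mc B_\tau$ contains all formal series in $y_d$ and the three variables of $\tau$. On this ring $\partial_\tau$ is surjective and $Y_\tau$ is a unit. So $y_ay_d=\partial_\tau(fY_\tau)$ for some $f\in\mc B_\tau$. By~\eqref{eq:multiplier}, $\mc B_{\tau'}$ contains
\[
 \partial_{\tau'}(y_ay_d)=\pm y_d+\mathrm{const}\cdot y_a .
\]
Hence it contains $y_d$, by Step~1. Now Prop.~\ref{prop:triangles}(1) shows that every $\mc B_\tau$ contains every $y_d$.

\emph{Step 3: conclusion.}
We have shown that $\mc O x^\tau\subseteq\bar{\mf p}$ for every triangle. Moreover $\{fx^\nu,x^\tau\}=(\partial_\tau f)\,x^{\nu+\tau}$, and $\partial_\tau$ is surjective on $\mc O$. By induction, $\mc Ox^\nu\subseteq\bar{\mf p}$ for all $\nu$ in the lattice $\Lambda$ generated by the triangles. By Prop.~\ref{prop:triangles}(2), $\Lambda$ has finite index in the lattice of $T$-invariant monomials. So $\sum_{\nu\in\Lambda}\mc Ox^\nu$ is a ring containing local coordinates on $P_0$, and it is dense in the completed local ring.
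\end{proof}

\section{Differential invariants of a block}\label{sec:block}

We keep the assumption $\dim\mf z\ge2$. Let $P$ be a smooth variety with function field $\C(V)^T$. It has dimension $d=N-\ell$, and $\Gamma$ acts on it birationally. Let $\chi=(\chi_1,\dots,\chi_\ell)$ be algebraically independent class functions of $L$, evaluated on the monodromy. They remain independent on $P$, by Lem.~\ref{lem:moment}. By the results recalled in \S\ref{sec:stokes}, after shrinking $P$ we have a $\Gamma$-invariant Poisson bivector $\pi$ whose leaves are the components of the fibres of the submersion $\chi$. Thus $P$ and $P_0$ have the same dimension and the same rank.

Put $R=\C[s_1,\dots,s_d]/(s_1,\dots,s_d)^{n+1}$. Then $\Fr_n(P)$ is a dense open subset of the variety $P(R)$ of $R$-valued points. Vector fields on $P$ lift to $P(R)$. This identifies the tangent space at a frame based at $x$ with the space of $n$-jets of vector fields at $x$. Let $\rho_n$ be the dimension of the subspace of jets of Hamiltonian fields. By the Darboux--Weinstein theorem, $\rho_n$ is the same for $P$ and for $P_0$.

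\begin{proof}[Proof of Thm.~\ref{thm:jets}]
Let $K$ be the field of $\Gamma$-invariant rational functions on $\Fr_n(P)$.

We first exhibit some invariants. Send a frame $\varphi$ to the $n$-jet of $\chi\circ\varphi$ and the $(n-1)$-jet of $\varphi^*\pi$. This is a $\Gamma$-invariant map $\sigma$, and its components generate a subfield $K_\sigma\subseteq K$. The kernel of $d\sigma$ consists of the $n$-jets $X$ with $X\chi=O(n+1)$ and $\mc L_X\pi=O(n)$. Take coordinates, including $\chi$, in which $\pi$ is constant, and represent $X$ by a polynomial field of degree at most $n$. For degree reasons, $X\chi$ and $\mc L_X\pi$ then vanish identically. So $X$ is Hamiltonian, by the Poincar\'e lemma with parameters. The converse is clear, and therefore
\[
 \trdeg K_\sigma=d\dim R-\rho_n .
\]

For the upper bound, pull $K$ back to the vector space $W=V\otimes R=V(R)$. The group $\Gamma$ acts on $W$ by polynomial automorphisms fixing $0$. The quadratic part of an element of $[\Gamma,\Gamma]$ on $W$ is the lift of its quadratic part on $V$, and lifting respects brackets. By Prop.~\ref{prop:commutators}, the Lie algebra of Lem.~\ref{lem:ziglin} thus contains the lifts of the Hamiltonian fields of all elements of $\mf p$. It also contains the linear fields $\mf t\otimes R$, since $K$ is invariant under $T(R)$.

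Take a general point of $W$. It lies over a general frame of $P_0$. There the fields $\mf t\otimes R$ span the tangent space to the fibre of $V^\circ(R)\to P_0(R)$, of dimension $\ell\dim R$. By Prop.~\ref{prop:dense}, the fields coming from $\mf p$ project onto a space of dimension $\rho_n$. Hence Lem.~\ref{lem:ziglin} gives
\[
 \trdeg K\le N\dim R-\ell\dim R-\rho_n=d\dim R-\rho_n .
\]
So $K$ is algebraic over $K_\sigma$. Hamiltonian fields annihilate $K_\sigma$, and hence they annihilate $K$.
\end{proof}

The case $n=0$ gives the statement needed for Thm.~\ref{thm:integrals}.

\begin{corollary}\label{cor:block}
Let $b$ be a block of corank at least two, and let $\Gamma_b'\subseteq\Gamma_b$ have finite index. Then $K_b^{\Gamma'_b}$ is algebraic over the field generated by the class functions of the formal monodromy in $M_b$ and of the monodromy in $L_b$.
\end{corollary}

\begin{proof}
The field $K_b^{\Gamma_b'}$ is algebraic over $K_b^{\Gamma_b}$, so let $f\in K_b^{\Gamma_b}$. For general $h\in T$ it restricts to a $\Gamma$-invariant rational function on $P$. By Thm.~\ref{thm:jets}, the restriction is locally constant on the fibres of $\chi$. A general element of $M_b$ is conjugate to such an $h$. So $f$ is locally constant on the general level sets of the class functions.
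\end{proof}

\begin{corollary}\label{cor:primitive}
Under the hypotheses of Thm.~\ref{thm:jets}, a $\Gamma$-invariant rational distribution on $P$ which is tangent to the symplectic leaves is either zero or their whole tangent distribution.
\end{corollary}

\begin{proof}
Reading the distribution in a frame gives an invariant rational map from $\Fr_1(P)$ to a Grassmannian. So the distribution is preserved by Hamiltonian flows. Those fixing a point induce the whole symplectic group on the tangent space to its leaf, and this representation is irreducible.
\end{proof}

\begin{remark}[Meromorphic first integrals]
The proof of Lem.~\ref{lem:ziglin} only uses that the invariants are quotients of power series at $0$. Hence every \emph{meromorphic} function $f$ on $V$ which is invariant under $\Gamma\times T$ satisfies $df\wedge d\chi_1\wedge\dots\wedge d\chi_\ell=0$.
\end{remark}

\section{Several levels and several poles}

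We return to the notation of \S\S\ref{sec:stokes}--\ref{sec:fission}.

\subsection{Several levels}\label{sec:levels}

\begin{proof}[Proof of Thm.~\ref{thm:integrals}]
Let $\F=\C(\mc A(Q))^H$, and let $K_0\subseteq\F$ be generated by (I1)--(I3). By \S\ref{sec:blocks}, a subgroup of finite index fixes $K_0$. So every element of $\F$ algebraic over $K_0$ has a finite orbit.

Conversely, let $f$ be a virtual first integral. Choose subgroups $\Gamma'_b\subseteq\Gamma_b$ of finite index which fix $f$ and every element of $K_0$.

\emph{Step 1: $f$ is algebraic over the compositum $K_1$ of $K_0$ and all the fields $K_b$.}
By Lem.~\ref{lem:twist}, $f$ is invariant under a power $\vartheta_k^e$ with $e\geq1$. So it is invariant under twisting by all powers of $h_k^e$. At a very general point, the centraliser of $h_k$ in $H_k$ is a maximal torus in which these powers are dense. Hence $f$ is invariant under all twists.

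Call two general points \emph{equivalent} if they have the same monodromy $\mu$, and if their data $(h_k,B^k)$ are $H_k$-conjugate for each $k$. Equivalent points differ by an element of $H$ and a sequence of twists. Indeed, use $H$ to make the data of level $1$ equal. If the data of level less than $k$ are equal, so are the elements $h_k$. The data of level $k$ are then conjugate by an element centralising $h_k$, and a twist makes them equal. At the end, the two elements $C$ differ by an element centralising $h_{p+1}$, which is a last twist. So $f$ is constant on general equivalence classes.

It remains to see that a general level set of $K_1$ is covered, on a dense open subset, by finitely many classes. By Rosenlicht's theorem, $K_b$ separates general $M_b$-orbits in $\mc S_b$. So for two general points in one level set, we can conjugate by $H_k$ to make the data $(h_k,B^k)$ agree in the adjoint group of $H_{k+1}$. The unipotent factors $B^k$ are then equal. The elements $h_k$ are conjugate and differ by a central element, which leaves finitely many possibilities. Thus $f$ takes finitely many values on a general level set, which proves Step~1.

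\emph{Step 2: removing the blocks of higher corank.}
Let $b$ have corank at least two. The group $\Gamma'_b$ fixes $f$, $K_0$, and the fields of all other blocks. By Cor.~\ref{cor:block}, $K_b^{\Gamma'_b}$ is algebraic over class functions of $h_k$ and $h_{k+1}$, and these lie in $K_0$. So Lem.~\ref{lem:descent} allows us to remove $K_b$ from the compositum. Doing this for each such block in turn shows that $f$ is algebraic over $K_0$.

The statement on orbit closures now follows from Lem.~\ref{lem:orbits}.
\end{proof}

\begin{remark}\label{rem:centre}
Multiplying $h$ by a central element of $G$ commutes with $\Gamma_Q\times H$ and permutes the level sets of (I1)--(I3). So the statement on orbit closures holds at every point which has a very general translate under the centre.
\end{remark}

\begin{proof}[Proof of Cor.~\ref{cor:density}]
If $Q$ has a single level, there is a single block, whose corank is the dimension of the centre of $H$. In corank at least two, Thm.~\ref{thm:integrals} shows that only the classes of $h$ and $\mu$ are conserved. In corank one, general orbits are finite by \S\ref{sec:blocks}.

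Suppose that there are several levels, and let $k$ be the highest. We apply Lem.~\ref{lem:moment} twice. For fixed general $h$, the class of $h_k$ varies with the Stokes factors of lowest level. For fixed general $h_k$, the class of $\mu$ varies over a dense subset of $G/\!/G$ with the factors of level $k$. Hence some class function of $h_k$ is not algebraic over those of $h$ and $\mu$. It is a first integral which is not constant on general leaves.
\end{proof}

\subsection{Several poles}\label{sec:global}

Let $Q_1,\dots,Q_m$ be the irregular types on a surface of genus $g$, and let $\mathbf H$ be the product of their centralisers. The wild character variety is the quotient by $G\times\mathbf H$ of
\[
 \mc R=\Bigl\{(a_j,b_j,x_i)\in G^{2g}\times\prod_i\mc A(Q_i)\ :\ \prod_j[a_j,b_j]\prod_i\mu(x_i)=1\Bigr\},
\]
and $\Gamma_{Q_i}$ acts on the entry $x_i$~\cite[\S\S8,~10]{B14}. The underlying local system is the point $(a_j,b_j,\mu(x_i))$ of the representation variety $X\simeq G^{2g+m-1}$ of the punctured surface. The components considered in Thm.~\ref{thm:global} are the irreducible components $\mc R_0\subseteq\mc R$ which dominate $X$. Their functions are the $(G\times\mathbf H)$-invariant rational functions on $\mc R_0$.

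The action of the global pure WMCG~\cite{DRT2} is generated by the local groups and by the mapping class group of the surface with one boundary circle at each pole. The latter group changes the underlying local system in the usual way, and it fixes the Stokes datum $(h,S)$ at every pole.

\begin{proof}[Proof of Thm.~\ref{thm:global}]
The listed functions have finite orbits, so only the converse needs proof. Let $K_{\mathrm{loc}}$ be generated by (I2) and (I3) at all poles, and let $f$ be a virtual first integral.

(1) As $(g,m)\ne(0,1)$, each local monodromy $X\to G$ is dominant modulo the centre of $G$. At a very general point of $\mc R_0$, each $x_i$ is very general in its fibre of $\mu$. So Thm.~\ref{thm:integrals} applies to $x_i$, by Rmk.~\ref{rem:centre}. The product of the local groups acts factor by factor, and the closure of an orbit is the product of the local orbit closures. Hence $f$ is algebraic over $\C(X)K_{\mathrm{loc}}$. By Lem.~\ref{lem:descent} for the group $G$, it is algebraic over $\C(X)^GK_{\mathrm{loc}}$.

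(2) We use the theorem of Pickrell--Xia~\cite{PX}. For $g\ge2$ and a connected compact group $G_c$, and for every choice of boundary conjugacy classes, the mapping class group acts ergodically on each connected component of the corresponding $G_c$-character variety.

Take $G_c$ to be a maximal compact subgroup of $G$. An invariant element of $\C(X)^G$ is then locally constant on almost all fibres of the boundary classes in $G_c^{2g+m-1}$. This compact group is Zariski dense in $X$, and so is any subset of full measure. Hence the invariant is algebraic over the class functions of the local monodromies. The same then holds for the invariants of any subgroup of finite index. Now combine (1) with Lem.~\ref{lem:descent}, applied to such a subgroup fixing $f$, with $K=\C(X)^G$ and $K'=K_{\mathrm{loc}}$.
\end{proof}

\section{Outlook}\label{sec:outlook}

Our results concern very general orbits. Special leaves are not covered. The main example is the sphere with a single pole, where $\mu=1$, and we do not classify the smaller invariant subvarieties either.

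In genus at most one, Thm.~\ref{thm:global}(1) and Lem.~\ref{lem:descent} reduce the global problem to the first integrals of the ordinary mapping class group on the tame character variety. We do not address that tame question.

Finally, it is natural to ask for the twisted analogue of Thm.~\ref{thm:integrals}, for the groups of~\cite{BDR,DRY}. Trivial Stokes data are still available there, but the formal monodromy is typically forced to be resonant. The characters of the linear action then need not separate the triangles, so Step~2 in the proof of Prop.~\ref{prop:commutators} would require a new idea.

\end{document}
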